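# Nonlinear stability of the vacuum of the classical Standard Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Higgs vacuum of the classical Standard Model on $\mathbb R^{1+3}$ is asymptotically stable under small smooth perturbations that are Coulomb outside a ball. The electric and colour charges need not vanish. Solutions are global and decay, and the massive fields scatter up to parallel transport along timelike rays. The theorem holds for a general class of Yang–Mills–Higgs–Dirac systems, including the electroweak theory and the Yang–Mills–Dirac equations with massive quarks.

## 1. Introduction

### 1.1 The equations

Let $G$ be a compact Lie group with an invariant inner product on $\mathfrak g$. The unknowns are:

- a connection $\mathcal D=\partial+\mathcal A$, with curvature $\mathcal F$;
- a Higgs field $\Phi$ in a real orthogonal representation $V$, with a smooth invariant potential $U$;
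- a classical (commuting) spinor $\psi\in(\mathbb C^2\otimes\mathsf R_L)\oplus(\mathbb C^2\otimes \mathsf R_R)$, where $\mathsf R_L,\mathsf R_R$ are unitary representations.

The signature is $(-+++)$ and all inner products are real. Put
$$\alpha^0=1,\qquad \alpha^a=\begin{pmatrix}-\sigma^a&0\\0&\sigma^a\end{pmatrix},\qquad M(\Phi)=\begin{pmatrix}0&Y(\Phi)\\Y(\Phi)^*&0\end{pmatrix},$$
where the Yukawa coupling $Y:V\to\operatorname{Hom}(\mathsf R_R,\mathsf R_L)$ is real-affine and equivariant. The field equations are
$$\mathcal D_\mu\mathcal F^{\mu\nu}=\Phi\diamond\mathcal D^\nu\Phi+j^\nu,\qquad \mathcal D^\mu\mathcal D_\mu\Phi=\nabla U(\Phi)+y,\qquad \alpha^\mu\mathcal D_\mu\psi+iM(\Phi)\psi=0.\tag{1.1}$$
Here, for $\xi\in\mathfrak g$ and $P\in V$,
$$\langle\Phi\diamond P,\xi\rangle=\langle\xi\Phi,P\rangle,\qquad \langle j^\nu,\xi\rangle=-\langle\psi,i\alpha^\nu\xi\psi\rangle,\qquad \langle y,P\rangle=\langle\psi,dM(P)\psi\rangle .$$

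Fix a critical point $\Phi_0$ of $U$. Let $K$ be its stabilizer, with Lie algebra $\mathfrak k$. Put $\mathfrak m=\mathfrak k^\perp$, $V^\perp=(\mathfrak g\Phi_0)^\perp$ and $M_0=M(\Phi_0)$. We assume:

- **(H1)** The Hessian of $U$ at $\Phi_0$ is positive definite on $V^\perp$.
- **(H2)** $\mathfrak k$ acts trivially on $\ker M_0$. That is, massless fermions are neutral.

The Standard Model has $G=SU(3)\times SU(2)\times U(1)$, $V=\mathbb C^2$, and $U$ a positive multiple of $(|\Phi|^2-|\Phi_0|^2)^2$. Then $V^\perp=\mathbb R\Phi_0$ and $\mathfrak k=\mathfrak{su}(3)\oplus\mathfrak u(1)_{\rm em}$, and $\ker M_0$ contains only neutrinos. So (H1) and (H2) hold, with or without Dirac neutrino masses. Taking $V=0$ gives the massive Yang–Mills–Dirac system. Taking $\Phi_0=0$ and no fermions gives the massive Yang–Mills–Klein–Gordon system.

### 1.2 Previous results

The energy of (1.1) has no sign, so even global existence is an issue. The best results I know on Minkowski space are the following.

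- **No masses.** Choquet-Bruhat and Christodoulou [3] proved small-data global existence for the conformally invariant system, for data without charge.
- **No fermions.** Eardley and Moncrief [6] proved global existence for Yang–Mills–Higgs fields. Wei, Yang and Yu [20] proved large-data decay in the massless case.
- **Broken abelian group.** Tsutsumi [19] and Dong, LeFloch and Wyatt [5] proved stability for the $U(1)$ Higgs model, which has no massless gauge field. The latter paper presents this as a step towards the non-abelian electroweak theory.
- **Unbroken abelian group.** For the massive Maxwell–Dirac system see Georgiev [10] and Flato, Simon and Taflin [8]. Precise asymptotics are due to Herr, Ifrim and Spitz [12]; see also [2]. For the massive Maxwell–Klein–Gordon system see [14, 7].
- **Unbroken non-abelian group with massive fermions.** Here I know only of local results, such as Pecher's [17].

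### 1.3 The new result

Fix $R>0$, put $t_0=R+1$, and write $r=|x|$. Smooth data $(\mathcal A_i,\mathcal F_{0i},\Phi,\mathcal D_0\Phi,\psi)$ at $t=t_0$ are *admissible* if they satisfy the Gauss constraint (the case $\nu=0$ of (1.1)) and, for some $q\in\mathfrak k$, equal $(0,\,qx_i/r^3,\,\Phi_0,\,0,\,0)$ for $r\ge R$. Section 8 shows that every small smooth $(\mathcal A_i,\Phi-\Phi_0,\psi)$ supported in the ball $B_R$ occurs in such data.

**Theorem 1.** *Assume (H1) and (H2), and fix an integer $N\ge20$. There are $\varepsilon_0,C>0$ such that admissible data with*
$$|q|+\|(\mathcal A_i,\mathcal F_{0i},\Phi-\Phi_0,\mathcal D_0\Phi,\psi)\|_{H^{N+3}(B_R)}\le\varepsilon\le\varepsilon_0$$
*give a smooth solution of (1.1) on $[t_0,\infty)\times\mathbb R^3$, unique up to gauge. For $r\ge t-1$ it is the Coulomb solution. For $r\le t-1$, put $\tau=\sqrt{t^2-r^2}$. In a unitary gauge $\Phi=\Phi_0+h$, $h\in V^\perp$, the Cartesian components satisfy*
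$$|\mathcal F^{\mathfrak k}|\le C\varepsilon\,\tau^{-2+18/N},\tag{1.2}$$
$$|\mathcal F^{\mathfrak m}|+|\mathcal D\Phi|+|h|+|\psi|\le C\varepsilon\begin{cases}t\,\tau^{-5/2}&\text{in general},\\ t^{-3/2}&\text{if }\ker M_0=0.\end{cases}\tag{1.3}$$

Since $\tau^2\ge t$ in this region, all these fields decay uniformly. Theorem 2 below gives the asymptotics.

To my knowledge, global existence is new for the Standard Model, for the electroweak theory with massive fermions, and for the massive non-abelian Yang–Mills–Dirac system. Decay is also new for the bosonic non-abelian models with massive charged fields. We do not treat general tails at spatial infinity, which [12, 14] allow in the abelian case.

### 1.4 Method

We start from the key idea of [12]. High energies are allowed to grow. The sharp decay of the spinor is then recovered from a transport equation along rays, which is unitary for the inner product defined by the hyperboloids. The current splits into a part along the rays and a harmless oscillatory part. We show that this structure holds for all massive fields of the Standard Model (Lemmas 4 and 9).

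In [12] the loop is closed by solving a linear wave equation for the potential. That is impossible for gluons, whose self-interaction decays at the same rate as the current. We replace it by a gauge-invariant, *damped* energy estimate at the level of one derivative of the curvature (Section 4).

We also use ideas from Klainerman's hyperboloidal method [13], its gauge-covariant form in Chae and Oh [1], Shatah's normal forms [18], and the fractional Morawetz multipliers of Lindblad and Sterbenz [15].

## 2. Reduction to $\mathbb R\times\mathbb H^3$

Write $(t,x)=\tau(\cosh\rho,\theta\sinh\rho)$ with $\theta\in\mathbb S^2$. The metric is $-d\tau^2+\tau^2g$, where $g$ is the metric of $\mathbb H^3$. Put
$$s=\log\tau,\qquad s_0=\log t_0,\qquad \omega=\cosh\rho=t/\tau,\qquad n=\nabla\rho .$$
The region $r\le t-1$ is $\rho\le s$.

### 2.1 Local theory

Let $P=\mathcal D\Phi$. Adjoin to (1.1) the identities $d_{\mathcal A}\mathcal F=0$ and $d_{\mathcal A}P=\mathcal F\Phi$. In either of the gauges $\mathcal A(\partial_t)=0$ and $\mathcal A(\partial_s)=0$, this gives a semilinear symmetric hyperbolic system for $(\mathcal A,\mathcal F,\Phi,P,\psi)$ whose constraints propagate. We use the classical theory of such systems [3, 6, 16]: local existence, uniqueness, finite speed of propagation, and smooth continuation while the unknowns stay bounded.

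For $r\ge t-1$ the solution is $\mathcal A_0=0$, $\mathcal A_i=(t-t_0)qx_i/r^3$, $\Phi=\Phi_0$, $\psi=0$. The set $\{t\ge t_0,\ r\le t-1,\ \tau\le t_0\}$ is compact. For small $\varepsilon$ the solution exists near this set, and the unknowns are $O(\varepsilon)$-close to the vacuum in $C^N$. It remains to solve for $s\ge s_0$.

### 2.2 Unitary gauge

Suppose that $\Phi$ stays in a small tubular neighbourhood of $G\Phi_0$ on a slab $[s_0,s_1]\times\mathbb H^3$. The slab is contractible, so the nearest-point map to $G\Phi_0\cong G/K$ lifts to $G$. We may therefore assume $\Phi=\Phi_0+h$ with $h\in V^\perp$. The remaining gauge group is $K$, and all norms below are invariant under it.

Split
$$\mathcal A=A+W,\qquad \mathcal F=\hat F+f,\qquad P=Z\Phi_0+P^\perp,$$
where $A,\hat F$ take values in $\mathfrak k$, the fields $W,f,Z$ in $\mathfrak m$, and $P^\perp$ in $V^\perp$. Define positive $K$-equivariant operators $m_0$ on $V^\perp$ and $m_1$ on $\mathfrak m$ by
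$$m_0^2=\operatorname{Hess}U(\Phi_0),\qquad \langle m_1^2\xi,\xi'\rangle=\langle\xi\Phi_0,\xi'\Phi_0\rangle .$$
Then $\Phi_0\diamond P=m_1^2Z$.

We write $X*X'$ for a sum of equivariant bilinear expressions whose coefficients are smooth functions of $h$. By equivariance, covariant derivatives of such expressions obey the product and chain rules. Projecting $P=\nabla^Ah+W(\Phi_0+h)$ to $\mathfrak g\Phi_0$ gives
$$W=Z+h*Z.\tag{2.1}$$

Now project (1.1) and the two adjoined identities, using $[\mathfrak k,\mathfrak m]\subset\mathfrak m$ and $\mathfrak k\Phi_0=0$. Let $\simeq$ denote equality modulo $\mathsf u*\mathsf u+\hat F*\mathsf u$, where $\mathsf u=(f,Z,h,P^\perp,\psi)$. We get
$$\begin{gathered}\nabla^{A,\mu}f_{\mu\nu}\simeq m_1^2Z_\nu,\qquad d_Af\simeq0,\qquad d_AZ\simeq f,\qquad \nabla^{A,\mu}Z_\mu\simeq0,\\ \nabla^Ah\simeq P^\perp,\qquad d_AP^\perp\simeq0,\qquad \nabla^{A,\mu}P^\perp_\mu\simeq m_0^2h,\qquad \alpha^\mu\nabla^A_\mu\psi+iM_0\psi\simeq0 .\end{gathered}\tag{2.2}$$
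The massless field satisfies exactly
$$\nabla^{A,\mu}\hat F_{\mu\nu}=\big(-[W^\mu,f_{\mu\nu}]+h\diamond P^\perp_\nu+j_\nu\big)^{\mathfrak k},\qquad d_A\hat F=-[W\wedge f]^{\mathfrak k}.\tag{2.3}$$
The curvature of $A$ is $\hat F_{\mu\nu}-[W_\mu,W_\nu]^{\mathfrak k}$.

### 2.3 Rescaled variables

From now on, tensor and spinor components refer to an orthonormal frame with $\partial_\tau$ as its time vector. For a two-form put $f^E_a=f_{0a}$ and $f^B_a=\frac12\epsilon_{abc}f_{bc}$. An arrow denotes the spatial part of a one-form.

Let $D_s,D_a$ be the connection on $\mathbb R\times\mathbb H^3$ given by $A$ and the product metric. The operators $D$, div and curl are spatial and covariant. The standard formulas for the metric $-d\tau^2+\tau^2g$ are
$$\begin{aligned}&\tau(d_AZ)^E=(D_s+1)\vec Z-DZ_0,&&\tau(d_AZ)^B=\operatorname{curl}\vec Z,\\ &\tau\nabla^{A,\mu}Z_\mu=-(D_s+3)Z_0+\operatorname{div}\vec Z,&&\tau\alpha^\mu\nabla^A_\mu\psi=(D_s+\tfrac32+\alpha^aD_a)\psi,\\ &\tau\nabla^{A,\mu}f_{\mu a}=-\big((D_s+2)f^E+\operatorname{curl}f^B\big)_a,&&\tau\nabla^{A,\mu}f_{\mu0}=-\operatorname{div}f^E,\\ &\tfrac\tau2\epsilon_{abc}(d_Af)_{0bc}=\big((D_s+2)f^B-\operatorname{curl}f^E\big)_a,&&\tau(d_Af)_{123}=\operatorname{div}f^B .\end{aligned}$$
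Define
$$u=(e,b,w,w_0,\phi,p_0,p,\Psi)=\tau^{3/2}\big(f^E,f^B,m_1\vec Z,m_1Z_0,m_0h,P^\perp_0,\vec P^\perp,\psi\big),$$
$$F=(E,B)=\tau^2(\hat F^E,\hat F^B).$$
Let $\mathcal R$ denote any expression of the form $\tau^{-1/2}u*u+\tau^{-1}F*u$. Then (2.2) becomes
$$\begin{aligned}&(D_s+\tfrac12)e+\operatorname{curl}b+\tau m_1w=\mathcal R,&&(D_s+\tfrac12)b-\operatorname{curl}e=\mathcal R,\\ &(D_s-\tfrac12)w-Dw_0-\tau m_1e=\mathcal R,&&(D_s+\tfrac32)w_0-\operatorname{div}w=\mathcal R,\\ &(D_s+\tfrac32)p_0-\operatorname{div}p+\tau m_0\phi=\mathcal R,&&(D_s-\tfrac12)p-Dp_0=\mathcal R,\\ &(D_s-\tfrac32)\phi-\tau m_0p_0=\mathcal R,&&(D_s+\alpha^aD_a+i\tau M_0)\Psi=\mathcal R,\end{aligned}\tag{2.4}$$
together with the constraints
$$\tau m_1b=\operatorname{curl}w+\mathcal R,\qquad \tau m_1w_0=-\operatorname{div}e+\mathcal R,\qquad \tau m_0p=D\phi+\mathcal R.\tag{2.5}$$

Split $\Psi=\Psi_0+\Psi_1$ along $\ker M_0\oplus(\ker M_0)^\perp$. Both $\alpha^a$ and $K$ preserve this splitting. Group the massive fields as
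$$v=(e,w,\phi,p_0,\Psi_1),\qquad v^c=(b,w_0,p),\qquad u^m=(v,v^c).$$
The mass matrix
$$\mathcal Mv=(m_1w,\,-m_1e,\,-m_0p_0,\,m_0\phi,\,iM_0\Psi_1)$$
is parallel, skew and invertible.

Put $\mathcal C(E,B)=(\operatorname{curl}B,-\operatorname{curl}E)$. Then (2.3) becomes
$$(D_s+\mathcal C)F=J,\qquad J=u^m*u^m,\qquad \operatorname{div}F=u^m*u^m.\tag{2.6}$$
The field $\Psi_0$ is absent here by (H2). The curvature $F^A=(E^A,B^A)$ of $A$ on $\mathbb R\times\mathbb H^3$ is
$$F^A=F+\tau^{-1}u*u.\tag{2.7}$$

For $\rho\ge s$ we have $u=0$ and, up to gauge, $F=(qn/\sinh^2\rho,\,0)$. In particular
$$\omega\le\tau\quad\text{on }\operatorname{supp}u.\tag{2.8}$$
The Coulomb tail and its derivatives are $O(e^{-2\rho})$, which justifies every integration by parts below.

On $\mathbb H^3$ put $\|X\|_k=\sum_{l\le k}\|D^lX\|_{L^2}$ and $\|X\|_*=\|X\|_0+\|X\|_\infty$.

**Theorem 2.** *Under the hypotheses of Theorem 1, for all $s\ge s_0$,*
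$$\|u\|_*+\|F\|_0+\|\omega^{-1/10}F\|_1\le C\varepsilon,\qquad \|F\|_\infty\le C\varepsilon\tau^{2/N}.$$
*In the gauge $x^\mu A_\mu=0$ there is a profile $v_\infty\in L^2\cap L^\infty(\mathbb H^3)$ with*
$$\|v-e^{-\tau\mathcal M}v_\infty\|_*+\|v^c\|_*\le C\varepsilon\tau^{-1/2}.$$
*Moreover $\|\Psi_0-\Psi_0^{\rm free}\|_2\le C\varepsilon\tau^{-1/4}$ for a solution $\Psi_0^{\rm free}$ of the free massless Dirac equation.*

The gauge $x^\mu A_\mu=0$ is Cronström's [4]. In any other unitary gauge, the profile is multiplied by the parallel transport along the ray. This is the non-abelian form of the logarithmic phase in [12].

Conservation of the current $\langle\psi,\alpha^\mu\psi\rangle$ gives $\|\Psi(s)\|_0=\|\psi(t_0)\|_{L^2}$. So if $\ker M_0=0$ and $\psi\not\equiv0$, then $v_\infty\ne0$ and the rate $t^{-3/2}$ is sharp.

## 3. The bootstrap

The following inequalities hold for any metric connection, with constants independent of it:
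$$\|X\|_{L^6}\lesssim\|X\|_1,\qquad \|X\|_\infty\lesssim\|X\|_1^{1/2}\|X\|_2^{1/2},\tag{3.1}$$
$$\|X\|_k\lesssim\|X\|_j^{\frac{l-k}{l-j}}\|X\|_l^{\frac{k-j}{l-j}}\quad(j<k<l),\qquad \|D^jX\|_{L^{2k/j}}\lesssim\|X\|_\infty^{1-j/k}\|X\|_k^{j/k}\quad(0<j\le k).\tag{3.2}$$
The first pair follows from the scalar inequalities and Kato's inequality $|\nabla|X||\le|DX|$. The second pair uses only integration by parts and Hölder's inequality, as in [11, §12]. It gives the Moser estimate
$$\sum_{i+j\le k}\big\||D^iX||D^jX'|\big\|_0\lesssim\|X\|_\infty\|X'\|_k+\|X\|_k\|X'\|_\infty,\tag{3.3}$$
and its usual extension to coefficients depending smoothly on $h$. Also $|\nabla^k\omega^\kappa|\lesssim\omega^\kappa$ for fixed $k$ and $\kappa$.

Put $\delta=\varepsilon^{1/2}$ and $\eta=2/N\le1/10$. Let $\mathcal U=(u,F)$ and
$$\mathcal B(s)=\|\omega^{1/4}u^m\|_*+\|\Psi_0\|_*+\|F\|_0+\|\omega^{-1/10}F\|_1+\tau^{-2}\|\mathcal U\|_N .$$
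By §2.1, $\mathcal B$ and all other norms used below are $O(\varepsilon)$ at $s=s_0$.

**Proposition 3.** *If $\varepsilon$ is small and $\mathcal B\le\delta$ on $[s_0,s_1]$, then $\mathcal B\le C\varepsilon$ there, with $C$ independent of $s_1$ and $\varepsilon$.*

We assume $\mathcal B\le\delta$ throughout Sections 4–6. By (3.2) and (3.3), for $0\le k\le N$,
$$\|\mathcal U\|_k+\|F^A\|_k\lesssim\delta\tau^{k\eta},\qquad \|u*u\|_k\lesssim\varepsilon\tau^{k\eta},\qquad \|\mathcal R\|_k\lesssim\varepsilon\tau^{k\eta-1/2}.\tag{3.4}$$
The last bound uses $\|D^{\le1}F\|_\infty\lesssim\delta\tau^{3\eta}\le\delta\tau^{1/2}$. The same fact gives the pointwise bounds
$$|\mathcal R|+\tau^{-1}|F^A||u|\lesssim\delta\tau^{-1/2}|u|,\qquad |D\mathcal R|\lesssim|D^{\le1}u|.\tag{3.5}$$
Time integrals are taken in $ds=d\tau/\tau$, so every negative power of $\tau$ is integrable.

## 4. The massless gauge field

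### 4.1 The spatial current is non-resonant

Write $[X\times X']_a=\epsilon_{abc}[X_b,X'_c]$.

**Lemma 4.** *There is $\tilde F=F+\tau^{-1}u*u$ such that $\tilde J=(D_s+\mathcal C)\tilde F$ is supported in $\{\rho\le s\}$, and*
$$\|\tilde J\|_1\lesssim\varepsilon\tau^{-1+2\eta},\qquad \|\omega^{1/2}\operatorname{div}\tilde F\|_0\lesssim\varepsilon .$$

*Proof.* Let $\mathcal S$ denote any expression $u*u+u*Du+u*\mathcal R$, and put $z=m_1^{-1}w$.

By (2.5), a term of $J$ with a factor from $v^c$ has the form $\tau^{-1}\mathcal S$. By (2.1), so does the error made in replacing $W$ by $Z$. In (2.3) we have
$$[W^\mu,f_{\mu a}]=-[W_0,f^E_a]-[\vec W\times f^B]_a,\qquad \tfrac12\epsilon_{abc}[W\wedge f]_{0bc}=[W_0,f^B_a]-[\vec W\times f^E]_a .$$
Therefore
$$J=\big(-\vec j(\Psi_1)^{\mathfrak k},\ [z\times e]^{\mathfrak k}\big)+\tau^{-1}\mathcal S .$$

Define $\mathcal N=(\mathcal N^E,\mathcal N^B)$ by
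$$\langle\mathcal N^E_a,\xi\rangle=-\tfrac12\langle\Psi_1,\alpha^a\xi M_0^{-1}\Psi_1\rangle\quad(\xi\in\mathfrak k),\qquad \mathcal N^B=\tfrac12[z\times z]^{\mathfrak k}.$$
The matrix $\alpha^a\xi M_0^{-1}$ is Hermitian. Indeed $\xi$ is skew and commutes with $\alpha^a$ and $M_0$, while $\alpha^a$ anticommutes with $M_0$. The pairing $[\,\cdot\times\cdot\,]$ is symmetric.

By (2.4), $D_s\Psi_1=-i\tau M_0\Psi_1$ and $D_sz=\tau e$, up to $\mathcal R$ and terms linear in $D^{\le1}u$. Hence $D_s\mathcal N=\tau J+\mathcal S$. So $\tilde F=F-\tau^{-1}\mathcal N$ satisfies $\tilde J=\tau^{-1}\mathcal S$, and $\|\mathcal S\|_1\lesssim\varepsilon\tau^{2\eta}$ by (3.3) and (3.4).

Finally, $\operatorname{div}\tilde F=u^m*u^m+\tau^{-1}u*Du$. Use the bound on $\omega^{1/4}u^m$ for the first term, and (2.8) for the second. ∎

### 4.2 A damped energy

Let $X=(X^E,X^B)$ be a pair of $\mathfrak k$-valued one-forms. Write $X_a=(X_a^E,X_a^B)$ and $X_n=n^aX_a$. The symbol of $\mathcal C$ is the symmetric map $\mathcal C_\zeta X=(\zeta\times X^B,-\zeta\times X^E)$.

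The kernel of $\mathcal C_n$ consists of the radial fields, and its other eigenvalues are $\pm1$. Let $X_\pm$ be the corresponding components of $X$. Thus $X_+$ is the outgoing radiation. Put $X_g=X-X_+$ and
$$\mathcal E_\lambda[X]=\int_{\mathbb H^3}e^{-\lambda\rho}|X_+|^2+\cosh(\lambda\rho)|X_n|^2+e^{\lambda\rho}|X_-|^2\ \approx\ \|\omega^{-\lambda/2}X_+\|_0^2+\|\omega^{\lambda/2}X_g\|_0^2 .$$

**Lemma 5.** *If $(D_s+\mathcal C)X=S$ and $0\le\lambda\le1$, then*
$$\begin{aligned}\tfrac12\Big(\frac{d}{ds}+\lambda\Big)\mathcal E_\lambda[X]\le\int\ &e^{-\lambda\rho}\big(\langle X_+,S_+\rangle+\langle X_n,S_n\rangle\big)+e^{\lambda\rho}\langle X_-,S_-\rangle\\ &+\sinh(\lambda\rho)\,\langle X_n,\,S_n+\operatorname{div}X\rangle .\end{aligned}$$

*Proof.* Put $T=\frac12|X|^2$, $T_a=\frac12\langle X,\mathcal C_aX\rangle$ and $T_{ab}=Tg_{ab}-\langle X_a,X_b\rangle$. The energy and momentum identities of Maxwell theory use only that $D$ is metric. They read
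$$\partial_sT+\nabla^aT_a=\langle X,S\rangle,\qquad \partial_sT_a+\nabla^bT_{ab}=\langle\mathcal C_aX,S\rangle-\langle X_a,\operatorname{div}X\rangle .$$
Let $c_\lambda=\cosh\lambda\rho$ and $s_\lambda=\sinh\lambda\rho$, so that $\frac12\mathcal E_\lambda=\int c_\lambda T-s_\lambda T_n$. We have
$$\nabla_a(s_\lambda n_b)=\lambda c_\lambda n_an_b+s_\lambda\coth\rho\,(g_{ab}-n_an_b),\qquad g^{ab}T_{ab}=T,\qquad T_{nn}=T-|X_n|^2 .$$
Integration by parts gives
$$\tfrac12(\mathcal E_\lambda'+\lambda\mathcal E_\lambda)+\int(s_\lambda\coth\rho-\lambda c_\lambda)|X_n|^2=\int\langle(c_\lambda-s_\lambda\mathcal C_n)X,S\rangle+s_\lambda\langle X_n,\operatorname{div}X\rangle .$$
The integral on the left is nonnegative, since $\tanh\lambda\rho\ge\lambda\tanh\rho$ by concavity. On the right, write $c_\lambda=e^{-\lambda\rho}+s_\lambda$ in the radial component. ∎

Apply Lemma 5 to $\tilde F$. For $\lambda=0$ the source is integrable in time. For $\lambda=1$, Lemma 4 and (2.8) give $\mathcal E_1'+\mathcal E_1\lesssim\varepsilon\mathcal E_1^{1/2}$. Hence
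$$\|\tilde F\|_0+\|\omega^{1/2}\tilde F_g\|_0\lesssim\varepsilon.\tag{4.1}$$

Put $\Theta=|F^A|+|\tilde F|$ and $\Theta_g=|F^A_g|+|\tilde F_g|$. The fields $F,F^A,\tilde F$ differ by terms $\tau^{-1}u*u$. So (4.1) and the bootstrap assumption give
$$\|\Theta\|_0+\|\omega^{1/2}\Theta_g\|_0\lesssim\varepsilon,\qquad \|\omega^{-1/10}\Theta\|_{L^2\cap L^6}\lesssim\delta.\tag{4.2}$$
Since $\omega^{1/10}\Theta\Theta_g\le(\omega^{-1/10}\Theta)^{3/2}(\omega^{1/2}\Theta_g)^{1/2}$, Hölder's inequality yields
$$\|\omega^{1/10}\Theta\Theta_g\|_0\lesssim\delta^{3/2}\varepsilon^{1/2}\le\varepsilon.\tag{4.3}$$

### 4.3 One derivative

Write $\tilde F=(\tilde E,\tilde B)$ and $F_1=\mathcal C\tilde F$. Since $[D_s,D_a]=E^A_a$ and $[D_a,D_b]=\epsilon_{abc}B^A_c$,
$$(D_s+\mathcal C)F_1=\mathcal C\tilde J+Q,\qquad \operatorname{div}F_1=Q',$$
where
$$Q=\big([E^A\times\tilde B],\,-[E^A\times\tilde E]\big),\qquad Q'=\big([B^A_c,\tilde B_c],\,-[B^A_c,\tilde E_c]\big).$$
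Both $Q$ and $Q'$ contain products of two outgoing components. These cancel in exactly the combinations that carry the large weights in Lemma 5.

**Lemma 6.** *$|Q_+|+|Q_-|+|Q_n+Q'|\lesssim\Theta\Theta_g$, and $|Q_n|\lesssim\Theta^2$.*

*Proof.* The second bound is clear. For the first, by bilinearity it suffices to show that the left side vanishes when $F^A_g=\tilde F_g=0$. In an oriented orthonormal frame with third vector $n$, this means
$$E^A=(a_1,a_2,0),\quad B^A=(a_2,-a_1,0),\quad \tilde E=(a_1',a_2',0),\quad \tilde B=(a_2',-a_1',0).$$
Then $Q$ is radial, and
$$Q_n=\big(-[a_1,a_1']-[a_2,a_2'],\ [a_2,a_1']-[a_1,a_2']\big)=-Q'.\qquad∎$$

**Lemma 7.** *$\|F\|_0+\|\omega^{-1/10}F\|_1\lesssim\varepsilon$, and $\|F\|_1\lesssim\varepsilon(1+s)$.*

*Proof.* For a $\mathfrak k$-valued one-form $X$, the Bochner formula gives
$$\|DX\|_0^2=\|\operatorname{curl}X\|_0^2+\|\operatorname{div}X\|_0^2+2\|X\|_0^2+O\Big(\int|B^A||X|^2\Big).$$
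The last integral is at most $\|B^A\|_0\|X\|_{L^4}^2\lesssim\varepsilon\|X\|_1^2$, so it can be absorbed. Apply this to the components of $\tilde F$ and of $\omega^{-1/10}\tilde F$. With Lemma 4 and (4.1), we get
$$\|\tilde F\|_1\lesssim\|F_1\|_0+\varepsilon,\qquad \|\omega^{-1/10}\tilde F\|_1\lesssim\mathcal E_{1/5}[F_1]^{1/2}+\varepsilon.\tag{4.4}$$

For $\lambda\in\{0,1/5\}$, Lemmas 4–6, (2.8) and (4.3) give
$$\Big(\frac d{ds}+\lambda\Big)\mathcal E_\lambda[F_1]\lesssim\varepsilon\,\mathcal E_\lambda[F_1]^{1/2}+\int\omega^{-\lambda}|(F_1)_n|\,\Theta^2 .$$
For $\lambda=1/5$ the integral is at most
$$\|(F_1)_n\|_0\,\|\omega^{-1/10}\Theta\|_{L^4}^2\lesssim\varepsilon\,\mathcal E_{1/5}[F_1]^{1/2}.$$
The damping term then gives $\mathcal E_{1/5}[F_1]\lesssim\varepsilon^2$.

For $\lambda=0$ we use this bound, (4.2) and (4.4). The integral is at most
$$\|\omega^{1/10}(F_1)_n\|_0\,\|\omega^{-1/10}\Theta\|_{L^4}\,\|\Theta\|_{L^4}\lesssim\varepsilon\,(\|F_1\|_0+\varepsilon).$$
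Hence $\|F_1\|_0\lesssim\varepsilon(1+s)$. The lemma follows from (4.1), (4.4) and $\|F-\tilde F\|_1\lesssim\varepsilon$. ∎

## 5. The top-order energy

**Lemma 8.** *$\|\mathcal U\|_N\lesssim\varepsilon\tau^2$ and $\|F\|_\infty\lesssim\varepsilon\tau^\eta$.*

*Proof.* By (3.1), (3.2) and Lemma 7,
$$\|F\|_\infty\lesssim\|F\|_1^{1-\frac1{2(N-1)}}\|F\|_N^{\frac1{2(N-1)}}\lesssim\delta(1+s)\tau^{\frac1{N-1}}\lesssim\delta\tau^\eta.\tag{5.1}$$

Equations (2.4) and (2.6) have the form
$$(D_s+\Gamma^aD_a+\tau\mathcal M+\Lambda)\,\mathcal U=(\mathcal R,J),$$
where $\mathcal M$ is extended by zero. All coefficients are parallel. The $\Gamma^a$ are symmetric, $\mathcal M$ is skew, and $|\Lambda|\le\frac32$.

Apply $D^k$ with $k\le N$. The Riemann tensor is parallel, so it contributes $O(|D^{k-1}\mathcal U|)$ to the commutator. The remaining commutator terms are products of $D^iF^A$ and $D^j\mathcal U$ with $i+j=k-1$. By (3.3), (3.4) and (5.1), their $L^2$ norms are
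$$\lesssim\delta\tau^\eta\cdot\delta\tau^{(N-1)\eta}=\varepsilon\tau^2 .$$
Also $\|(\mathcal R,J)\|_N\lesssim\varepsilon\tau^2$ by (3.4). Therefore
$$\frac d{ds}\|D^k\mathcal U\|_0\le\tfrac32\|D^k\mathcal U\|_0+C\|D^{k-1}\mathcal U\|_0+C\varepsilon e^{2s},$$
where the middle term is absent for $k=0$. Since $\frac32<2$, induction on $k$ gives the first claim. Inserting it in (5.1) gives the second. ∎

## 6. Transport along rays

**Lemma 9.** *There is a field $\tilde v$ such that, pointwise,*
$$|\tilde v-v|+|v^c|\lesssim\tau^{-1}|D^{\le1}u|,\qquad |(D_s+\tau\mathcal M)\tilde v|\lesssim\delta\tau^{-1/2}|u|+\tau^{-1}|D^{\le2}u| .$$

*Proof.* By (2.4), $(D_s+\tau\mathcal M+L)v=\gamma$, where
$$Lv=\big(\tfrac12e,\,-\tfrac12w,\,-\tfrac32\phi,\,\tfrac32p_0,\,\alpha^aD_a\Psi_1\big),\qquad \gamma=(-\operatorname{curl}b,\,Dw_0,\,0,\,\operatorname{div}p,\,0)+\mathcal R .$$
On each of the blocks $(e,w)$, $(\phi,p_0)$ and $\Psi_1$, one checks directly that
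$$L\mathcal M=-\mathcal ML .$$
Put $\tilde v=v+\frac1{2\tau}\mathcal M^{-1}Lv$. The anticommutation cancels the term $Lv$, leaving
$$(D_s+\tau\mathcal M)\tilde v=\gamma+\frac1{2\tau}\mathcal M^{-1}\big(L(\gamma-Lv-v)+[D_s,L]v\big).$$
By (2.5) and (3.5),
$$|v^c|\lesssim\tau^{-1}|D^{\le1}u|,\qquad |\gamma|\lesssim\delta\tau^{-1/2}|u|+\tau^{-1}|D^{\le2}u| .$$
Moreover $|L(\gamma-Lv-v)|\lesssim|D^{\le2}u|$ and $|[D_s,L]v|\lesssim|F^A||u|$. The latter is covered by (3.5). ∎

Since $D_s$ is metric and $\mathcal M$ is skew, $\partial_s|\tilde v|\le|(D_s+\tau\mathcal M)\tilde v|$. Integrating along rays gives, for any fixed $\kappa\ge0$,
$$\|\omega^\kappa u^m(s)\|_*\lesssim\varepsilon+\tau^{-1}\|\omega^\kappa u(s)\|_4+\int_{s_0}^s\Big(\delta e^{-s'/2}\|\omega^\kappa u\|_*+e^{-s'}\|\omega^\kappa u\|_4\Big)ds'.\tag{6.1}$$

**Proof of Proposition 3.** By Lemmas 7 and 8, it remains to bound
$$\mathcal Y=\sup_{[s_0,s_1]}\big(\|\omega^{1/4}u^m\|_*+\|\Psi_0\|_*\big).$$

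By (H2), $\Psi_0$ solves $(\partial_s+\mathsf D)\Psi_0=\mathcal R$, where $\mathsf D=\alpha^a\nabla_a$ is the free Dirac operator of $\mathbb H^3$. This operator is skew-adjoint and elliptic, and it commutes with $\partial_s$. By (3.4),
$$\|\Psi_0\|_*\lesssim\|\Psi_0\|_2\lesssim\|\Psi_0\|_0+\|\mathsf D^2\Psi_0\|_0\lesssim\varepsilon+\int_{s_0}^s\|\mathcal R\|_2\,ds'\lesssim\varepsilon.\tag{6.2}$$

By (2.8), interpolation and Lemma 8,
$$\|\omega^{1/4}u\|_*\lesssim\delta\tau^{1/4},\qquad \|\omega^{1/4}u\|_4\lesssim\tau^{1/4+4\eta}\,\mathcal Y^{1-4/N}\varepsilon^{4/N}.$$
Since $\frac14+4\eta<1$, (6.1) with $\kappa=\frac14$ and (6.2) give $\mathcal Y\lesssim\varepsilon+\mathcal Y^{1-4/N}\varepsilon^{4/N}$. Young's inequality yields $\mathcal Y\lesssim\varepsilon$. ∎

## 7. Proof of Theorems 1 and 2

### 7.1 Global existence

Take $\varepsilon$ so small that $C\varepsilon<\delta/2$. By Proposition 3 and continuity, the unitary gauge exists and $\mathcal B\le C\varepsilon$ on the maximal interval of existence $[s_0,s_*)$.

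Suppose $s_*<\infty$. The gauge-invariant norms $|\mathcal F|,|\Phi|,|P|,|\psi|$ stay bounded up to $s_*$. In the gauge $\mathcal A(\partial_s)=0$ we have $\partial_s\mathcal A=\mathcal F(\partial_s,\cdot)$, so $\mathcal A$ stays bounded too. Outside the compact set $\{\rho\le s_*\}$ the solution is explicit. It therefore continues past $s_*$, a contradiction.

By uniqueness, this solution patches with those of §2.1. Parallel transport in $t$ puts the result in temporal gauge on $[t_0,\infty)\times\mathbb R^3$. The bounds in the first line of Theorem 2 are Proposition 3 and Lemma 8.

### 7.2 Asymptotics

Use the remaining $K$-valued gauge freedom to impose $A(\partial_s)=0$. By Lemma 9,
$$\|\partial_s(e^{\tau\mathcal M}\tilde v)\|_*+\|\tilde v-v\|_*+\|v^c\|_*\lesssim\varepsilon\tau^{-1/2}+\varepsilon\tau^{-1+4\eta}\lesssim\varepsilon\tau^{-1/2}.$$
So $v_\infty=\lim e^{\tau\mathcal M}\tilde v$ exists and has the stated property. The claim for $\Psi_0$ follows from Duhamel's formula, as in (6.2), because $\|\mathcal R\|_2\lesssim\varepsilon\tau^{-3/10}$. This proves Theorem 2.

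### 7.3 Decay of the matter fields

Our frame differs from the Cartesian frame by a boost of rapidity $\rho$. This changes the norm of a spinor, one-form or two-form by a factor at most $e^\rho\le2\omega$. So the left side of (1.3) is $\lesssim\omega\tau^{-3/2}|u|$, which gives the general bound.

If $\ker M_0=0$, then $u=u^m$. Let $\mathcal Y'=\sup_{[s_0,s_1]}\|\omega^{5/2}u\|_*$. By (2.8), $\|\omega^{5/2}u\|_N\lesssim\varepsilon\tau^{9/2}$. Interpolation gives
$$\|\omega^{5/2}u\|_4\lesssim\tau^{18/N}\,\mathcal Y'^{\,1-4/N}\varepsilon^{4/N}.$$
Since $18/N<1$, (6.1) gives $\mathcal Y'\lesssim\varepsilon+\delta\mathcal Y'+\mathcal Y'^{\,1-4/N}\varepsilon^{4/N}$. Thus $\mathcal Y'\lesssim\varepsilon$ uniformly in $s_1$, and
$$\omega\tau^{-3/2}|u|\lesssim\varepsilon(\omega\tau)^{-3/2}=\varepsilon t^{-3/2}.$$

### 7.4 Decay of the gauge field

For (1.2) it suffices to prove $\omega|F|\lesssim\varepsilon\tau^{9\eta}$. Let $\Omega$ range over the three rotation fields. They satisfy $\Omega\perp n$ and $|\Omega|+|\nabla\Omega|\lesssim\omega$. Put
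$$(\mathcal L_\Omega X)_a=\Omega^bD_bX_a+X_b\nabla_a\Omega^b,\qquad \mathcal Z(s)=\varepsilon+\sup_{s'\le s}\sum_\Omega\|\mathcal L_\Omega\tilde F(s')\|_0 .$$

*Step 1: a pointwise bound.* We have $\big|\Omega|\tilde F|\big|\le|\mathcal L_\Omega\tilde F|$. A unit ball $\mathsf B$ centred at a point $x$ with $\rho(x)\ge2$ subtends a solid angle $O(\omega(x)^{-2})$. On each sphere $\rho=\text{const}$, use Hölder's inequality and $H^1(\mathbb S^2)\subset L^{2/\eta}(\mathbb S^2)$. This gives
$$\|\tilde F\|_{L^2(\mathsf B)}\lesssim\omega(x)^{-1+\eta}\mathcal Z .$$
For $\rho(x)\le2$ the same bound follows from (4.1). With a cutoff $\chi$ adapted to $\mathsf B$,
$$|\tilde F(x)|\lesssim\|\chi\tilde F\|_2\lesssim\|\chi\tilde F\|_0^{1-\eta}\|\chi\tilde F\|_N^{\eta}\lesssim\omega(x)^{-1+2\eta}\tau^{2\eta}\mathcal Z .$$
Use $\omega\le\tau$ for $\rho\le s$, and the explicit Coulomb field for $\rho\ge s$. Since also $\omega\tau^{-1}|u|^2\lesssim\varepsilon$, we obtain
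$$\|\omega\Theta\|_\infty+\|\omega F\|_\infty\lesssim\tau^{4\eta}\mathcal Z.\tag{7.1}$$

*Step 2: the energy estimate.* Since $\Omega$ is Killing,
$$[\mathcal L_\Omega,D_s+\mathcal C]\tilde F=-[E^A\cdot\Omega,\tilde F]+\sum_a\big[(B^A\times\Omega)_a,\mathcal C_a\tilde F\big].$$
Suppose $F^A_g=0$. Then $B^A=-n\times E^A$, so $B^A\times\Omega=(E^A\cdot\Omega)n$. The commutator becomes $[E^A\cdot\Omega,(\mathcal C_n-1)\tilde F]$, which vanishes if also $\tilde F_g=0$. By bilinearity, it is $O(\omega\Theta\Theta_g)$ in general.

Apply Lemma 5 with $\lambda=0$. By Lemma 4, (2.8) and (4.2),
$$\frac d{ds}\|\mathcal L_\Omega\tilde F\|_0\lesssim\tau\|\tilde J\|_1+\|\omega^{1/2}\Theta_g\|_0\|\omega^{1/2}\Theta\|_\infty\lesssim\varepsilon\tau^{2\eta}+\varepsilon\|\Theta\|_\infty^{1/2}\|\omega\Theta\|_\infty^{1/2}.$$
By Lemma 8 and (7.1), integration gives $\mathcal Z\lesssim\varepsilon\tau^{2\eta}+(\varepsilon\tau^{5\eta}\mathcal Z)^{1/2}$. Hence $\mathcal Z\lesssim\varepsilon\tau^{5\eta}$, and (7.1) yields $\omega|F|\lesssim\varepsilon\tau^{9\eta}$. This proves Theorem 1. ∎

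## 8. Admissible data

In Cartesian components, the Gauss constraint is $\mathcal D_i\mathcal F_{0i}+\Phi\diamond P_0=j^0$. Take any $(\mathcal A_i,\mathcal F'_{0i},\Phi-\Phi_0,P_0',\psi)\in C_c^\infty(B_R)$ that is small in $H^{N+4}$. We correct $\mathcal F_{0i}'$ and $P_0'$ so that the constraint holds.

Fix a smooth vector field $E_c$ equal to $x/r^3$ for $r\ge R/2$. Let $\operatorname{div}^{-1}$ be Bogovskii's right inverse of the divergence on functions of mean zero [9, §III.3]. It maps $H_0^k(B_R)$ to $H_0^{k+1}(B_R)$ for all $k$, and it preserves $C_c^\infty(B_R)$. For $\beta\in H_0^{N+3}(B_R;\mathfrak g)$, put $q=\frac1{4\pi}\int\beta^{\mathfrak k}$ and
$$\mathcal F_{0\cdot}=\mathcal F_{0\cdot}'+qE_c+\operatorname{div}^{-1}(\beta^{\mathfrak k}-q\operatorname{div}E_c),\qquad P_0=P_0'+(m_1^{-2}\beta^{\mathfrak m})\Phi_0 .$$
The constraint becomes
$$\beta+(\Phi-\Phi_0)\diamond\big((m_1^{-2}\beta^{\mathfrak m})\Phi_0\big)+[\mathcal A_i,\mathcal F_{0i}-\mathcal F_{0i}']=\beta_0,$$
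where $\beta_0\in C_c^\infty(B_R)$ is given and small in $H^{N+3}$.

The left side is a small linear perturbation of the identity, so a Neumann series solves the equation. The second term is multiplication by a small smooth matrix, and the third gains a derivative. Both have compact support in $B_R$. Hence $\beta\in C_c^\infty(B_R)$, and the resulting data are admissible and small.

## References

1. M. Chae, S.-J. Oh, *Small data global existence and decay for relativistic Chern–Simons equations*, arXiv:1512.03039.
2. Y. Cho, K. Lee, *The global dynamics for the Maxwell–Dirac system*, arXiv:2406.18887.
3. Y. Choquet-Bruhat, D. Christodoulou, *Existence of global solutions of the Yang–Mills, Higgs and spinor field equations in 3+1 dimensions*, Ann. Sci. École Norm. Sup. 14 (1981).
4. C. Cronström, *A simple and complete Lorentz-covariant gauge condition*, Phys. Lett. B 90 (1980).
5. S. Dong, P. G. LeFloch, Z. Wyatt, *Global evolution of the U(1) Higgs boson: nonlinear stability and uniform energy bounds*, Ann. Henri Poincaré 22 (2021).
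6. D. Eardley, V. Moncrief, *The global existence of Yang–Mills–Higgs fields in 4-dimensional Minkowski space I, II*, Comm. Math. Phys. 83 (1982).
7. A. Fang, Q. Wang, S. Yang, *Global solution for massive Maxwell–Klein–Gordon equations with large Maxwell field*, arXiv:1902.08927.
8. M. Flato, J. Simon, E. Taflin, *Asymptotic completeness, global existence and the infrared problem for the Maxwell–Dirac equations*, Mem. Amer. Math. Soc. 127 (1997).
9. G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.
10. V. Georgiev, *Small amplitude solutions of the Maxwell–Dirac equations*, Indiana Univ. Math. J. 40 (1991).
11. R. Hamilton, *Three-manifolds with positive Ricci curvature*, J. Differential Geom. 17 (1982).
12. S. Herr, M. Ifrim, M. Spitz, *Modified scattering for the three dimensional Maxwell–Dirac system*, Ann. PDE 12 (2026), art. 14.
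13. S. Klainerman, *Global existence of small amplitude solutions to nonlinear Klein–Gordon equations in four space-time dimensions*, Comm. Pure Appl. Math. 38 (1985).
14. S. Klainerman, Q. Wang, S. Yang, *Global solution for massive Maxwell–Klein–Gordon equations*, arXiv:1801.10380.
15. H. Lindblad, J. Sterbenz, *Global stability for charged-scalar fields on Minkowski space*, Int. Math. Res. Pap. (2006).
16. A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.
17. H. Pecher, *Local well-posedness of the coupled Yang–Mills and Dirac system for low regularity data*, arXiv:2103.06770.
18. J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).
19. Y. Tsutsumi, *Stability of constant equilibrium for the Maxwell–Higgs equations*, Funkcial. Ekvac. 46 (2003).
20. D. Wei, S. Yang, P. Yu, *On the global dynamics of Yang–Mills–Higgs equations*, arXiv:2203.12143.
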